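\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sl}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\begin{document}
\title{Polynomial Convergence of the Critical Point and of the Percolation Probability in a Long Range Site Percolation Model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Add to $\Z^d$, $d\geq2$, all bonds of length $k$ in the coordinate directions, and open the sites independently with probability $p$. De Lima, Sanchis and Silva proved that the threshold of this model tends to $p_c(\Z^{2d})$. We prove that the error is at most $Ck^{-c}$, and that the percolation probability converges at the same speed, uniformly in $p$. Bonds of several lengths are allowed. The proof rests on a finite size criterion for percolation in slabs, which also gives polynomial decay of the critical one-arm probability in every dimension at least three.
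\end{abstract}
{\footnotesize Keywords: long range percolation; percolation threshold; slabs; one-arm probability}

\section{Introduction and Notation}

Each site of a graph $G$ is open with probability $p$, independently of the others. We write $\P$ for this law and $\omega_V$ for the configuration in a set $V$. The event $\{A\con B\text{ in }V\}$ occurs if a path of open sites of $V$, possibly a single site, joins $A$ to $B$. The \emph{clusters of $V$} are the connected components of its open sites. For transitive $G$, let $\theta^G(p)$ be the probability that a given site is in an infinite cluster, and let $p_c(G)$ be the threshold.

In the nearest neighbour lattice $\Z^D$, let $B_s(x)=\{y:\|y-x\|_\infty\le s\}$, with boundary $\partial B_s(x)=\{y:\|y-x\|_\infty=s\}$, and put
\[B_s=B_s(0),\qquad \pi(s)=\P(0\con\partial B_s),\qquad \Sl_N=\Z^2\times[-N,N]^{D-2}.\]

Let $G^k$ be $\Z^d$ with all bonds of lengths $1$ and $k$ in the coordinate directions. De Lima, Sanchis and Silva \cite{LSS} proved that $p_c(G^k)\to p_c(\Z^{2d})$, without a rate. This is now an instance of the locality of the critical point \cite{MT,EH,TN}, and the limit is approached strictly from above \cite{MS}. The best rate known to us that holds in all dimensions is $C/\sqrt{\log k}$. It follows, for bond percolation, from the slab estimate of Duminil-Copin, Kozma and Tassion \cite{DKT}. Sharp slab estimates are available in high dimensions \cite{GHL}. In its simplest form, Theorem \ref{main} below gives $p_c(G^k)-p_c(\Z^{2d})\le Ck^{-c}$ for every $d\geq2$.

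We use the gluing inequality conjectured by Kozma and Nitzan \cite{KN} and proved in 2026 \cite{Le,BL,OA}; see \cite{Go,Jo} for expositions. For independent site percolation on a finite graph, with arbitrary probabilities in $[0,1]$, for a site $o$ and for sets $A\neq\emptyset$ and $T$,
\begin{equation}\label{KN}
\P(o\con A,\ o\con T)\geq\P(o\con A)\min_{x\in A}\P(x\con T).
\end{equation}
This is the ``joint connection comparison'' of \cite[Section 2]{OA}, stated there for independent hyperedges. To get the site form, replace each site by the hyperedge formed by itself and its incident bonds, as in that paper. Once $o$ is conditioned to be open, its connections are the same in both models, and $\P(x\con T)$ can only increase. Note that (\ref{KN}) remains valid after conditioning on $\omega_U$ for a deterministic set $U$.

Inequality (\ref{KN}) implies $\theta^{\Z^D}(p_c)=0$ \cite{KN}. According to \cite[Section 10.1]{Is}, the only known quantitative form of this, outside the plane and high dimensions, is $\pi(N)\le\exp(-c\log^*N)$ at $p_c$, where $\log^*$ is the iterated logarithm. We shall obtain a power law.

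\section{The main result}

Fix $d\geq2$ and $n\geq1$, and put $D=d(n+1)$. For $\vec k=(k_1,\dots,k_n)$ with all $k_i\geq2$, let $G^{\vec k}$ be $\Z^d$ with the bonds of lengths $1,k_1,k_1k_2,\dots,k_1\cdots k_n$ in the coordinate directions. Let $k=\min_ik_i$ and $K=\lfloor k/9\rfloor$.

Lemmas 1 and 2 of \cite{LSS} say that $\theta^{G^{\vec k}}$ is at most $\theta^{\Z^D}$, and at least the percolation probability of any site of the slab $(\Z\times\prod_i\{0,\dots,k_i-1\})^d$. This slab contains a copy of $\Sl_{4K}$, so
\begin{equation}\label{sand}
\P(0\con\infty\text{ in }\Sl_{4K})\le\theta^{G^{\vec k}}(p)\le\theta^{\Z^D}(p).
\end{equation}
The next two lemmas compare the two ends of (\ref{sand}). They hold for every $D\geq3$ and are proved in Section 3.

\begin{lemma}\label{crit}
There are $\eta\in(0,1/2)$, $c_0>0$ and $N_0$, depending only on $D$, with the following property. If $p\in[0,1]$, if $N\geq N_0$ is a power of two and if $\pi(N)\geq N^{-\eta}$, then
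\[\P(0\con\infty\text{ in }\Sl_N)\geq c_0\,\pi(N).\]
\end{lemma}

\begin{lemma}\label{most}
Under the hypotheses of Lemma \ref{crit}, for every integer $K\geq N^2$,
\[\theta^{\Z^D}(p)\le\P(0\con\infty\text{ in }\Sl_{4K})+2De^{-c_0\sqrt N/16}.\]
\end{lemma}

Let $k$ be large and let $N$ be the largest power of two with $N^2\le K$. If $\pi(N)<N^{-\eta}$, then $\theta^{\Z^D}(p)<N^{-\eta}$. Otherwise Lemma \ref{most} applies. In both cases (\ref{sand}) gives $\theta^{\Z^D}(p)-\theta^{G^{\vec k}}(p)\le Ck^{-\eta/2}$.

In particular, $\theta^{\Z^D}(p)\le Ck^{-\eta/2}$ for $p<p_c(G^{\vec k})$. On the other hand, the mean field bound \cite{AB,CC} states that $\theta^{\Z^D}(p)\geq c(p-p_c(\Z^D))$ for some $c>0$ and all $p\geq p_c(\Z^D)$. This yields our main result.

\begin{theorem}\label{main}
For all $d\geq2$ and $n\geq1$ there are $c,C>0$ such that, for every $\vec k$ and with $k=\min_ik_i$,
\[0\le p_c(G^{\vec k})-p_c(\Z^{d(n+1)})\le Ck^{-c},\]
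\[0\le\theta^{\Z^{d(n+1)}}(p)-\theta^{G^{\vec k}}(p)\le Ck^{-c}\qquad\text{for all }p\in[0,1].\]
\end{theorem}

\section{Proofs of the Lemmas}

Both proofs use a repeated form of (\ref{KN}). Split the sites of a finite graph into $Y_0,\dots,Y_m$, put $V_j=Y_0\cup\dots\cup Y_j$, and let $o\in Y_0$. Let $A_j\subset Y_j$, $j\geq1$, satisfy $\P(x\con T\text{ in }Y_j)\geq\tau$ for all $x\in A_j$. Then
\begin{equation}\label{rep}
\P(o\con A_j\text{ in }V_j\text{ for at least $i$ values of $j$},\ o\ncon T)\le e^{-\tau i}.
\end{equation}
Indeed, let $\chi_j$ and $\zeta_j$ be the indicators of $\{o\con A_j\text{ in }V_j\}$ and $\{o\ncon T\text{ in }V_j\}$. By (\ref{KN}), $\E[\chi_j\zeta_j\mid\omega_{V_{j-1}}]\le(1-\tau)\E[\chi_j\mid\omega_{V_{j-1}}]$. Hence $\zeta_je^{\tau(\chi_1+\dots+\chi_j)}$ is a supermartingale, and (\ref{rep}) follows.

\bigskip
\noindent{\it Proof of Lemma \ref{crit}}

\medskip
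Inequality (\ref{KN}) lets a cluster restart in a chosen direction, but only with probability of order $\pi$. As in \cite{KN}, we improve on this by conditioning on a set $U$ and restarting from sites that are favourable given $\omega_U$. The difficulty is that a cluster may avoid these sites. We take for $U$ a random union of thin layers, and prove by induction on scales that all but very few long clusters meet favourable sites for a fair proportion of the choices of $U$ (Steps 2--5). A renormalization then enlarges the range of scales on which $\pi$ is nearly constant, until the exceptional clusters disappear (Steps 6--8).

A \emph{scale} is a power of two. We choose constants $\delta,\rho,a,M_0,\eta,N_0$ in this order, each depending only on $D$ and on the previous ones. Here $\delta$ and $\eta$ are small, $\rho$ and $a$ are large multiples of $16$, and $M_0$ is a large scale. Put $b=\rho a$. The letter $C$ denotes constants depending only on $D$ and $b$. Thus $M^Ce^{-\sqrt M}$ is as small as we wish for $M\geq M_0$.

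\medskip
\noindent{\bf Step 1: a regular scale.}
Let $\kappa(s)$ be the expected number of clusters of $B_{2s}$ that meet both $B_s$ and $\partial B_{2s}$. Covering $B_{2s}$ by translates of $B_s$ gives $\kappa(2s)\le8^D\kappa(s)$. Also $\kappa(1)\le3^D$ and $\kappa(N/2)\geq\pi(N)$.

Say that a cluster of $V$ is \emph{$s$-anchored} at one of its sites $y$ if $B_{3s}(y)\subset V$ and $y\con\partial B_{3s}(y)$. It then contains a cluster of $B_{2s}(z)$ meeting $B_s(z)$ and $\partial B_{2s}(z)$, where $z=s\lfloor y/s\rfloor$. So, for every $V$ and $\ell\geq s$,
\begin{equation}\label{count}
\E\,\#\{\text{clusters of $V$ that are $s$-anchored in }B_\ell\}\le(4\ell/s)^D\kappa(s).
\end{equation}

For $0\le i\le\log_2N-2$, consider the nonnegative numbers
\[\alpha_i=\log_2\frac{\pi(2^i)}{\pi(2^{i+1})},\qquad\beta_i=3D+\log_2\frac{\kappa(2^i)}{\kappa(2^{i+1})}.\]
The sum of $\alpha_i/\eta+\beta_i/(4D)$ is at most $2\log_2N$. The intervals on which this sequence has average above $20$ cover at most $\frac15\log_2N$ indices, as one sees by taking a subcover with overlap at most two. Choose an index $i_*$ outside them with $s_*:=2^{i_*}\in[N^{1/3},N^{2/3}]$. For every scale $X\in[2,N^{1/4}]$ we have
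\begin{equation}\label{reg}
\pi(s_*/X)\le X^{40\eta}\pi(s_*X),\qquad\sum_{s_*/X\le2^i<s_*X}\beta_i\le160D\log_2X .
\end{equation}
Write $\pi_*=\pi(s_*)$ and $\kappa_*=\kappa(s_*)$. Both are at least $N^{-\eta}$, and $\kappa_*\le N^D$.

The \emph{levels} are $M_0,M_0^2,M_0^4,\dots$, up to the first one that is at least $N^\eta$, which we call the top level. We require $\eta\le1/(800b)$. By (\ref{reg}), for each level $M$ and all scales $s,s'\in[s_*M^{-10b},s_*M^{10b}]$,
\begin{equation}\label{comp}
\pi(s)\le\sqrt M\,\pi(s'),\qquad\kappa(s)\le M^C\kappa(s').
\end{equation}
Every scale used at level $M$ lies in this range.

A random collection is \emph{negligible} at level $M$ if its expected size is at most $M^Ce^{M-M^2}\kappa_*$. A union of $M^C$ negligible collections is negligible.

\medskip
\noindent{\bf Step 2: relay systems.}
For scales $w\le\ell$, define a \emph{plate} and its enlargement by
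\[Z=Z(w,\ell)=[0,w)\times[-\ell,\ell]^{D-1},\qquad Z^+=[0,w)\times[-\ell-w,\ell+w]^{D-1}.\]
The plate has level $M$ if $w,\ell\in[s_*M^{-b},s_*M^b]$. A \emph{crossing} is an open path in $Z$ from $\{x_1=0\}$ to $\{x_1=w-1\}$. A \emph{crossing cluster} is a cluster of $Z^+$ that contains a crossing. An open path from $B_w(z)$ to $\partial B_{2w}(z)$ contains a crossing of one of $2D$ plates congruent to $Z(w,2w)$. We call them the \emph{plates around $z$}. Their enlargements lie in $B_{3w}(z)$.

Let $F$ be an event depending on finitely many sites, and let $F_y$ be its translate by $y$. A \emph{relay system} for $F$ in $Z$, of level $M$ and strength $q$, consists of a finitely supported law $\nu$ on subsets $U$ of $[0,w)\times\Z^{D-1}$ and of $\omega_U$-measurable sets $R_U\subset Z^+$ with the following properties.
\begin{itemize}
\item[(R1)] $\P(F_y\mid\omega_U)\geq q$ for all $y\in R_U$.
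\item[(R2)] Put two sites of $R_U$ in the same \emph{class} if they are equal or connected in $U\cap Z^+$. For each $U$, the expected number of classes is at most $e^{\sqrt M}\kappa_*$.
\item[(R3)] The expected number of crossing clusters $\mathcal C$ with $\nu\{U:\mathcal C\cap R_U\neq\emptyset\}<q/1000$ is at most $e^{-M}\kappa_*$.
\end{itemize}

\begin{claim}\label{c1}
Let $Z(w,\ell)$ have level $M$. Every event $F\subset\{0\con\partial B_w\}$ as above with $\P(F)\geq\pi_*/M$ has a relay system in $Z(w,\ell)$ of level $M$ and strength $M^{-4}$.
\end{claim}

\begin{claim}\label{c2}
Let $Z(w,\ell)$ have level $M$, where $M$ is not the top level. Put $r=wM^{-a}$ and $\Lambda_h=\{x:|x_1-h|\le4r\}$. Let $M^{-2}\le\lambda<1$, and suppose that
\begin{equation}\label{H}
\P\big(0\con\partial B_w,\ \P(F\mid\omega_{\Lambda_h})\geq\lambda\big)\geq\frac{\pi_*}{2M}\qquad\text{for all integers }|h|\le r.
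\end{equation}
Then $F$ has a relay system in $Z(w,\ell)$ of level $M$ and strength $\lambda^2$.
\end{claim}

At the top level, Claim \ref{c1} holds with $U=\emptyset$ and $R_U=Z^+$, because $\P(F)\geq M^{-2}$ and $|Z^+|\le N^D\le e^{\sqrt M}\kappa_*$.

At any other level, Claim \ref{c2} with $\lambda=M^{-2}$ implies Claim \ref{c1}. Indeed, $F$ is contained in $\{0\con\partial B_r\}$, which is determined by $\omega_{\Lambda_h}$, so
\[\P\big(F,\ \P(F\mid\omega_{\Lambda_h})<\lambda\big)\le\lambda\pi(r)\le\pi_*/(2M).\]
It is therefore enough to prove Claim \ref{c2} at level $M$ assuming Claim \ref{c1} at level $M^2$. We do this in Steps 3--5.

\medskip
\noindent{\bf Step 3: crossing clusters meet many relays.}
Let $r\le s\le W\le\ell$ be scales in $[s_*M^{-2b},s_*M^{2b}]$ with $W\geq M^{21}s$. Cut $Z(W,\ell)^+$ into the cells
\[Y_j=Z(W,\ell)^+\cap\{16sj\le x_1<16s(j+1)\},\qquad0\le j\le m:=W/(16s)-1,\]
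and put $V_j=Y_0\cup\dots\cup Y_j$. Note that $m\geq M^{20}$. Fix an offset $0\le\xi\le s-r$. For $j\geq1$ let $\xi_j=16sj+8s+\xi$ and $Z_j=Z(r,\ell)+\xi_je_1$. Then $B_{6s}(x)\subset Y_j$ for all $x\in Z_j^+$.

Let $F'\subset\{0\con\partial B_r\}$ satisfy $\P(F')\geq\pi_*/M^2$. It has a relay system in $Z(r,\ell)$ of level $M^2$ and strength $M^{-8}$. Translate this system to each $Z_j$, and draw sets $U_j$ from its law, independently of each other and of $\omega$. Let $R_j$ be the corresponding relay sets, and let $\F$ be the $\sigma$-algebra generated by all the $U_j$ and $\omega_{U_j}$.

A \emph{root} is a cluster of $Y_0$ containing a crossing of $Z(16s,\ell)$. Every crossing cluster of $Z(W,\ell)$ contains a root. Roots are $s$-anchored, so by (\ref{count}) their expected number is at most $M^C\kappa_*$. We claim that
\begin{equation}\label{many}
\parbox{0.85\textwidth}{all but a negligible collection of crossing clusters of $Z(W,\ell)$ contain a root $O$ such that $O\con R_j$ in $V_j$ for at least $mM^{-9}$ values of $j$.}
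\end{equation}

Choose a crossing in each crossing cluster, and let $O$ be the root in which it starts. For each $j$, the crossing connects $O$ in $V_j$ to a crossing cluster $\mathcal C_j$ of $Z_j$. Discard the clusters for which some $\mathcal C_j$ is exceptional in (R3). Their expected number is at most $me^{-M^2}\kappa_*$.

For each remaining cluster, given $\omega$, the events $\{\mathcal C_j\cap R_j\neq\emptyset\}$ are independent and have probability at least $2M^{-9}$. Fewer than $mM^{-9}$ of them occur with probability at most $\exp(-mM^{-9}/4)\le e^{-M^2}$. This proves (\ref{many}).

\medskip
\noindent{\bf Step 4: thin slices of a cluster are small.}
For scales $s_*M^{-2b}\le r\le s\le s_*M^b$, put $W=M^{21}s$ and
\[u=u(r,s)=M\,\frac rs\,\frac{W^D\pi(s)}{\kappa(4W)}.\]
Let $H=H(r,s)$ be the event that $0\con\partial B_r$ and that the cluster of $0$ in $B_{6s}$ has at least $u$ sites in $\{|x_1|\le2r\}$. We show that
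\begin{equation}\label{light}
\P(H)<\pi_*/M^2 .
\end{equation}

Suppose not. Mark each site independently with probability $\min(1,1/u)$. We regard a mark as an open pendant site, so that reaching a marked site is a connection event.

Apply Step 3 with $\ell=2W$, with $F'=H$, and with an offset $\xi\in8r\Z\cap[0,s-r]$. Let $T_\xi$ be the set of marks with $\xi_j-2r\le x_1<\xi_j+3r$ for some $j$. Given $\F$, each $x\in R_j$ is connected to $T_\xi$ in $Y_j$ with probability at least $(1-1/e)M^{-8}\geq M^{-9}$. Condition on $\F$ and $\omega_{Y_0}$, and apply (\ref{rep}) to each root. Since $mM^{-18}\geq M^2$, it follows from (\ref{many}) that all but a negligible collection of crossing clusters reach $T_\xi$.

There are at least $s/(8r)$ offsets, and the sets $T_\xi$ are disjoint. So all but a negligible collection of crossing clusters contain at least $s/(8r)$ marked sites.

Each cluster counted by $\kappa(4W)$ contains a crossing cluster of a plate of width $W$ around a point of $W\Z^D\cap B_{4W}$. So the expected number of crossing clusters of $Z(W,2W)$ is at least $\kappa(4W)/(2D9^D)$. By (\ref{comp}), a negligible collection accounts for at most half of this.

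Finally, each site of a crossing cluster is connected to distance $s$. Counting marked sites in expectation therefore gives
\[\frac s{8r}\cdot\frac{\kappa(4W)}{4D9^D}\le\frac{(7W)^D\pi(s)}u .\]
This says $M\le32D\,63^D$, which is false. Hence (\ref{light}) holds.

\medskip
\noindent{\bf Step 5: proof of Claim \ref{c2}.}
Write $Z=Z(w,\ell)$. For $h\in\Z$, define the $\omega_{\Lambda_h}$-measurable set
\[\Sigma_h=\{y:|y_1-h|\le r,\ y\con\partial B_{3r}(y),\ \P(F_y\mid\omega_{\Lambda_h})\geq\lambda\}.\]

\emph{(a) An intermediate scale.} The range $[rM^{a/4},wM^{-a/4}]$ contains at least $a/88$ consecutive intervals of ratio $M^{22}$. By (\ref{reg}) with $X=M^{2b}$, on one of them, say $[s,M^{22}s]$, the $\beta_i$ add up to at most $88\cdot320D\rho\log_2M$. This bounds $\kappa(s)/\kappa(4M^{21}s)$, and so
\begin{equation}\label{u}
u(r,s)\le M^{c_1}\,rs^{D-1}\pi_*/\kappa(s),
\end{equation}
where $c_1$ depends on $D$ and $\rho$ \emph{but not on $a$}. Put $c_2=c_1+11$. We choose $a$ so that $a/4\geq2c_2+21$. Both $s/r$ and $w/s$ are then at least $M^{2c_2+21}$.

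\emph{(b) Meeting $\Sigma_h$ for many $h$.} Let $F'$ be the event that $0\con\Sigma_h$ in $B_{3s}$ for at least $sM^{-c_1-2}$ integers $h$ with $6r\le|h|\le4s$. It implies $0\con\partial B_r$, and it depends on finitely many sites, all in $\{|x_1|\le5s\}$. We show that $\P(F')\geq\pi_*/M^2$.

Count the pairs $(y,h)$ such that $y\in B_s\cap\Sigma_h$, $y\con\partial B_w(y)$, and $H(r,s)_y$ fails. By (\ref{H}) and (\ref{light}), their expected number is at least
\[(2r+1)|B_s|\,\pi_*\Big(\frac1{2M}-\frac1{M^2}\Big).\]
The cluster of such a $y$ in $B_{2s}$ is counted by $\kappa(s)$. Since $H_y$ fails, a given cluster and a given $h$ account for fewer than $u(r,s)$ pairs.

Call a cluster of $B_{2s}$ poor if it meets $\Sigma_h$ for fewer than $2sM^{-c_1-2}$ values of $h$. By (\ref{u}), poor clusters contribute at most $2rs^D\pi_*/M^2\le(2r+1)|B_s|\pi_*/M^2$ pairs in expectation. If the cluster of $y$ is not poor, then $F'_y$ occurs, because $12r\le sM^{-c_1-2}$. Each $y$ is in at most $2r+1$ pairs. Therefore $\P(F')\geq\pi_*(\frac1{2M}-\frac2{M^2})\geq\pi_*/M^2$.

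\emph{(c) The relay system.} Apply Step 3 to this $F'$, with $W=w$ and $\xi=0$. Let
\[I_j=\{h\in\Z:5r\le|h-\xi_j|\le5s\},\qquad\text{so that }9s\le|I_j|\le11s.\]
For $h\in I_j$, the layer $\Lambda_h$ lies in $\{16sj\le x_1<16s(j+1)\}$ and misses all the sets $U_i$. Let $\Sigma_h'=\{y\in\Sigma_h:B_{3r}(y)\subset Z^+\}$. For $\sigma=(\sigma_1,\dots,\sigma_m)\in\prod_jI_j$, put
\[U(\sigma)=\bigcup_j\Lambda_{\sigma_j},\qquad R(\sigma)=\Big\{y\in\bigcup_j\Sigma'_{\sigma_j}:\P(F_y\mid\omega_{U(\sigma)})\geq\lambda^2\Big\}.\]
Let $\nu$ be the uniform law of $\sigma$, and let $\langle\cdot\rangle$ denote the average over $\sigma$. Property (R1) holds by definition. Property (R2) follows from (\ref{count}) and (\ref{comp}), since distinct classes lie in distinct $r$-anchored clusters of $U(\sigma)\cap Z^+$. It remains to prove (R3).

\emph{(d) Regular relays.} For $x\in R_j$, let
\[f_\sigma(x)=\P(x\con R(\sigma)\text{ in }Y_j\mid\F,\omega_{U(\sigma)}),\qquad g_\sigma(x)=\P(x\con\Sigma'_{\sigma_j}\text{ in }Y_j\mid\F,\omega_{U(\sigma)}).\]
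Then $f_\sigma\le g_\sigma$, and $g_\sigma(x)$ depends on $\sigma$ only through $\sigma_j$. Both functions are constant on each class of $R_j$. Since $\P(F'_x\mid\F)\geq M^{-8}$, we have
\[\mu(x):=\E[\langle g_\sigma(x)\rangle\mid\F]\geq M^{-8}M^{-c_1-2}/11\geq M^{-c_2}.\]

We also have $\E[\langle f_\sigma(x)\rangle\mid\F]\geq\lambda\mu(x)/2$. To see this, fix $\sigma$ and condition on $\F$ and on all sites with $16sj\le x_1<16s(j+1)$. If $x\con\Sigma'_{\sigma_j}$ in $Y_j$, choose a site $y\in\Sigma'_{\sigma_j}$ so connected to $x$. The other layers are still unconditioned, so $\P(F_y\mid\omega_{U(\sigma)})$ has conditional mean $\P(F_y\mid\omega_{\Lambda_{\sigma_j}})\geq\lambda$. It is therefore at least $\lambda^2$ with probability at least $\lambda/(1+\lambda)\geq\lambda/2$.

We now use Finner's inequality \cite{Fi}, in the manner of \cite{GLSS}. It states that
\[\E\prod_\sigma\psi_\sigma^{\gamma_\sigma}\le\prod_\sigma(\E\psi_\sigma)^{\gamma_\sigma}\]
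for nonnegative functions $\psi_\sigma$ of independent variables and weights $\gamma_\sigma\geq0$, provided that the functions using any given variable have total weight at most one.

Each site lies in $U(\sigma)$ with $\nu$-probability at most $r/s$, so we may take $\gamma_\sigma=\nu(\sigma)s/r$. Let $\phi_\sigma\in[0,1]$ be functions of $\omega_{U(\sigma)}$, and let $\bar\phi=\E\langle\phi_\sigma\rangle$. With $\psi_\sigma=e^{\pm\phi_\sigma}$ we get $\E e^{\pm(s/r)\langle\phi_\sigma\rangle}\le\exp((s/r)\bar\phi(e^{\pm1}-1))$. Hence each of the events $\langle\phi_\sigma\rangle\le\bar\phi/2$ and $\langle\phi_\sigma\rangle\geq2\bar\phi$ has probability at most $e^{-s\bar\phi/(8r)}$.

Call $x\in R_j$ \emph{regular} if
\[\langle f_\sigma(x)\rangle\geq\lambda\mu(x)/4\qquad\text{and}\qquad\langle g_\sigma(x)\rangle\le2\mu(x).\]
Given $\F$, the bound just proved shows that a class is irregular with probability at most $e^{-M^2}$. By (R2) at level $M^2$, the expected number of classes of each $R_j$ is at most $e^M\kappa_*$. Each class meets at most one cluster of $Z^+$. So the crossing clusters that contain an irregular relay are negligible.

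\emph{(e) Conclusion.} By (\ref{many}) and (d), all but a negligible collection of crossing clusters contain a root $O$ and regular relays $x_j\in R_j$, $j\in\mathcal J$, with $O\con x_j$ in $V_j$ and $|\mathcal J|\geq mM^{-9}$. Fix such a cluster and put
\[\bar\mu=\sum_{j\in\mathcal J}\mu(x_j)\geq|\mathcal J|M^{-c_2}\geq1,\qquad X_\sigma=\sum_{j\in\mathcal J}f_\sigma(x_j).\]
With $\omega$ and the $U_j$ fixed, the numbers $g_\sigma(x_j)$ are independent under $\nu$. Hence $\langle X_\sigma\rangle\geq\lambda\bar\mu/4$ and $\langle X_\sigma^2\rangle\le4\bar\mu^2+2\bar\mu\le6\bar\mu^2$. The Paley--Zygmund inequality gives
\[\nu\{\sigma:X_\sigma\geq\lambda\bar\mu/8\}\geq\lambda^2/384.\]

Let $\tau=M^{-c_2-3}$ and $A_j^\sigma=\{x\in R_j:f_\sigma(x)\geq\tau\}$. If $X_\sigma\geq\lambda\bar\mu/8$, then $X_\sigma\geq2\tau|\mathcal J|$, and so
\begin{equation}\label{lucky}
O\con A_j^\sigma\text{ in }V_j\text{ for at least }\tau mM^{-9}\text{ values of }j.
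\end{equation}

Call a root \emph{unlucky for $\sigma$} if (\ref{lucky}) holds but $O\ncon R(\sigma)$ in $Z^+$. Fix $\sigma$ and condition on $\F$, $\omega_{U(\sigma)}$ and $\omega_{Y_0}$. By (\ref{rep}), each root is unlucky with probability at most $\exp(-\tau^2mM^{-9})\le e^{-M^2}$. By Markov's inequality, the roots that are unlucky for a $\nu$-fraction at least $\lambda^2/1000$ of the $\sigma$ are negligible.

Every remaining crossing cluster meets $R(\sigma)$ for a fraction at least $\lambda^2/384-\lambda^2/1000\geq\lambda^2/1000$ of the $\sigma$. This proves (R3). Both claims are now established, and (\ref{light}) holds at every level below the top.

\medskip
\noindent{\bf Step 6: steering at a flat scale.}
Let $M$ be a level other than the top one. Call a scale $t\in[s_*,s_*M^{b/2}]$ \emph{flat at level $M$} if
\[\pi(t)\geq(1-\delta)\,\pi(tM^{-2a}).\]
Fix such a $t$. Let $w$ be the scale with $4(D+15)\le t/w<8(D+15)$, and let $r=wM^{-a}$.

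An \emph{orthant face} is a set $\Phi=\{x:x_i=\epsilon_it,\ 0\le\epsilon_jx_j\le t\text{ for all }j\}$, with signs $\epsilon_j$. There are $D2^D$ of them. Put $F^\Phi=\{0\con\Phi\text{ in }B_t\}$ and $\delta_1=(2\delta)^{1/(D2^D)}$.

We have $\pi(r)-\pi(t)\le\delta\pi(r)$. By Markov's inequality, $\P(0\ncon\partial B_t\mid\omega_{B_r})\le2\delta$ with probability at least $\pi(r)/2$. When this happens, the Harris inequality gives a face with $\P(F^\Phi\mid\omega_{B_r})\geq1-\delta_1$. By symmetry, any prescribed face has this property with probability at least $\pi(r)/(2D2^D)$.

Given such a configuration in $B_r$, and $|h|\le r$, the probability that $F^\Phi$ occurs and that $\P(F^\Phi\mid\omega_{\Lambda_h})\geq1-4\delta_1$ is at least $1-\delta_1-1/4\geq1/2$. In view of (\ref{comp}), condition (\ref{H}) holds with $\lambda=1-4\delta_1$. So each $F^\Phi$ has a relay system, with a law $\nu^\Phi$ and strength $1-8\delta_1\geq1/2$, in each plate $Z$ around each $z\in w\Z^D$.

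Let $R^\Phi_U=\{y\in Z^+:\P(F_y^\Phi\mid\omega_U)\geq1-8\delta_1\}$, which contains the relay set. Call a crossing cluster $\mathcal C$ of $Z$ \emph{defective} if $\nu^\Phi\{U:\mathcal C\cap R_U^\Phi\neq\emptyset\}<1/2000$ for some $\Phi$. Let $\D_z$ be the union of the defective clusters of the plates around $z$. It is determined by the sites of $B_{2t}(z)$. By (R3), the expected number of these clusters is at most $Ce^{-M}\kappa_*$.

Fix $o\in B_w$ and let $L=\{o\con\partial B_{5w}(o)\}$. In the rest of this step, connections take place in a finite set $V\supset B_{5w}(o)$. Suppose that $B_{2t}(z)\subset V$, and let $\P'$ be $\P$ conditioned on the states of any set of sites outside $B_{2t}(z)$. With $T=B_{3w}(z)+\Phi$, we claim that
\begin{equation}\label{one}
\P'(L,\ o\con B_w(z),\ o\ncon\D_z\cup T)\le64000D\,\delta_1\,\P'(L).
\end{equation}

On this event the cluster of $o$ contains a non-defective crossing cluster of one of the $2D$ plates around $z$. So it meets $R_U^\Phi$ for a fraction at least $1/2000$ of the sets $U$ of that plate. For each $U$, we apply (\ref{KN}) given $\omega_U$ and get
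\[\P'(o\con R_U^\Phi,\ o\ncon T)\le\frac{8\delta_1}{1-8\delta_1}\,\P'(o\con R_U^\Phi,\ o\con T)\le16\delta_1\P'(L).\]
The last inequality holds because $R_U^\Phi$ and $T$ are at distance at least $t-6w\geq10w$. Averaging over $U$ and summing over the plates proves (\ref{one}).

For $v\in\Z^2\times\{0\}^{D-2}$, define the \emph{block} $Q_v=B_{7t}((14t+1)v)$ and its \emph{core} $Q_v^\circ=B_{2t}((14t+1)v)$. For adjacent $v,v'$, let $\D_{vv'}$ be the union of the $\D_z$ with $B_{2t}(z)\subset Q_v\cup Q_{v'}$. If $V$ contains both blocks and $\P'$ conditions only on sites outside them, then
\begin{equation}\label{two}
\P'(L,\ o\con Q_v^\circ,\ o\ncon Q_{v'}^\circ\cup\D_{vv'})\le\delta_2\,\P'(L),
\end{equation}
where $\delta_2$ is $\delta_1$ times a constant depending only on $D$.

To prove this, exclude the events in (\ref{one}) for all these $z$ and all $\Phi$. Their number is bounded in terms of $D$. Suppose that $L$ occurs and $o\ncon\D_{vv'}$. From any site $x$ of the cluster of $o$ with $B_{3t}(x)\subset Q_v\cup Q_{v'}$, we can then move to a site of that cluster in $x+\Phi+B_{4w}$, for any $\Phi$ we choose.

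Measure coordinates from the centre of $Q_{v'}$, and always choose signs pointing towards this centre. Up to an added error of $4w$, a move with normal direction $i$ reduces $(|x_i|-t)^+$ by $t$ (or to zero) and does not increase any other $(|x_j|-t)^+$. Starting in $Q_v^\circ$, make $16$ moves along the axis of $v'-v$ and one along each other axis. The total error is at most $4w(D+15)\le t$. So all these moves are allowed, and they end in $Q_{v'}^\circ$. This proves (\ref{two}).

\medskip
\noindent{\bf Step 7: exploration.}
We follow the dynamic renormalization of \cite{GM}, in the form given in \cite[Section 4]{KN}. Fix $\varepsilon>0$ such that $c_0:=\theta^{\Z^2}(1-12\varepsilon)>0$, and an integer $J$ with $(1-\varepsilon)^J\le\varepsilon$. Choose $\delta$ so that $4J\delta_2\le\varepsilon$. With $\D=\bigcup_z\D_z$, we show that
\begin{equation}\label{ren}
\P\big(o\con\infty\text{ in }\Sl_{7t}\ \text{ or }\ o\con\D\ \big|\ L\big)\geq c_0 .
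\end{equation}

We work under $\P(\cdot\mid L)$ and reveal blocks one at a time, starting with $Q_0$. Let $E$ be the revealed set. An unrevealed block $v$ is \emph{ready} if $\{o\con Q_v^\circ\text{ in }E\cup Q_v\}$ has conditional probability at least $1-\varepsilon$. It remains ready when other blocks are revealed. At the start, block $0$ is ready. The exploration is \emph{absorbed} once $o\con\D_{vv'}$ in $E$ for two adjacent revealed blocks.

Consider a self-avoiding path $v_0,\dots,v_i$ of unrevealed blocks, with $J\le i\le2J$ and $v_0$ ready. Reveal them in order, but stop just before any of the last $J$ that is ready at its turn. Then
\begin{equation}\label{path}
\text{with conditional probability at least $1-3\varepsilon$, we stop or are absorbed.}
\end{equation}
Indeed, let $\mathcal E_j=\{o\con Q_{v_j}^\circ\text{ in }E\cup Q_{v_0}\cup\dots\cup Q_{v_j}\}$. By (\ref{two}), except with probability $\varepsilon+2J\delta_2$, either all the $\mathcal E_j$ occur or revealing the whole path leads to absorption. The probability that the last $J$ of these events occur, with none of their blocks ready at its turn, is at most $(1-\varepsilon)^J$. This gives (\ref{path}).

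Call the blocks indexed by $(J+1)\Z^2$ \emph{junctions}. Neighbouring junctions are separated by a corridor of $J$ blocks. We examine junctions one at a time. We begin with $0$, and afterwards always take an unexamined neighbour of an accepted junction.

To examine a junction, start from the ready block in the corridor coming from an accepted neighbour (from block $0$ the first time), and reveal the blocks up to and including the junction. Continue along each corridor leading to an unexamined junction, stopping just before a ready block. Accept the junction if all these corridors have produced a ready block. From the moment of absorption, accept every junction.

A corridor is touched only when one of its two ends is examined, so the blocks we need are unrevealed. Apply (\ref{path}) to each outgoing corridor separately. Each junction is then accepted with conditional probability at least $1-12\varepsilon$. By comparison with site percolation on $\Z^2$, infinitely many junctions are accepted with probability at least $c_0$.

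A ready block other than $0$ is adjacent to the cluster of $o$ in $E$. So if infinitely many junctions are accepted without absorption, then $o\con\infty$ in $\Sl_{7t}$. This proves (\ref{ren}). The argument also works with $2\delta_2$ in place of $\delta_2$.

\medskip
\noindent{\bf Step 8: removing the defects.}
By (\ref{reg}), the scale $s_*$ is flat at level $M_0$ if $\eta$ is so small that $M_0^{-80a\eta}\geq1-\delta$. We show that a flat scale $t$ at level $M$ produces one at level $M^2$.

Keep the notation of Step 6 and put $s=tM^{b/4}$. Call $o\in B_w$ \emph{trapped} if
\[o\con\partial B_{5w}(o),\qquad o\con\D,\qquad o\ncon\partial B_s(o).\]
By (\ref{ren}), $c_0\pi(t)\le\pi(s)+\P(o\text{ is trapped})$ for every $o\in B_w$.

The cluster of a trapped site lies in $B_{2s}$ and contains a defective cluster. The expected number of defective clusters in $B_{2s}$ is at most $M^Ce^{-M}\kappa_*$. If $o$ is trapped and $H(w,s)_o$ fails, its cluster has fewer than $u(w,s)\le M^Cw^D\pi_*/\kappa_*$ sites in $B_w$. By (\ref{light}) and (\ref{comp}),
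\[\frac1{|B_w|}\sum_{o\in B_w}\P(o\text{ is trapped})\le\frac{\pi_*}{M^2}+M^Ce^{-M}\pi_*\le\frac{c_0}2\pi(t).\]
Hence $\pi(s)\geq c_0\pi(t)/2$.

The range $[t,s]$ consists of $\rho/16$ intervals of ratio $M^{4a}$. We choose $\rho$ so that $(1-\delta)^{\rho/16}<c_0/2$. One of these intervals then has an upper end $t'$ with $\pi(t')\geq(1-\delta)\pi(t'M^{-4a})$. Since $s_*\le t'\le s_*M^b$, the scale $t'$ is flat at level $M^2$.

By induction there is a flat scale $t$ at the last level $M$ below the top, and there $M\geq N^{\eta/2}$. For $N\geq N_0$ we get
\[\P(\D_{vv'}\neq\emptyset)\le Ce^{-M}N^D\le\delta_2N^{-\eta}\le\delta_2\pi(t).\]
The set $\D_{vv'}$ depends only on the two blocks. In Step 7, inequality (\ref{two}) is used only with $\P'(L)=1$ or $\P'(L)=\pi(5w)\geq\pi(t)$. In these cases it now holds with $\D_{vv'}$ deleted and $\delta_2$ doubled. Step 7 with $o=0$, and with no absorption, gives
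\[\P(0\con\infty\text{ in }\Sl_{7t})\geq c_0\pi(5w)\geq c_0\pi(N).\]
Since $7t\le N$, the lemma is proved. \qed

\bigskip
\noindent{\it Proof of Lemma \ref{most}}

\medskip
Let $\tau=c_0N^{-1/2}/4$. By Lemma \ref{crit}, each site percolates with probability at least $4\tau$ in any copy of $\Sl_N$ centred at it.

Let $0\in W\subset W'$ be finite sets and let $i$ be a direction. Suppose that every $x\in W$ is connected to $T$ in $W'\cap\{y:|y_i-x_i|\le N\}$ with probability at least $\tau$. Apply (\ref{rep}) with $Y_0=W'\cap\{y_i\le N\}$ and
\[Y_j=W'\cap\{|y_i-j(2N+1)|\le N\},\qquad A_j=W\cap\{y_i=j(2N+1)\},\qquad1\le j\le N/4.\]
Doing the same in the opposite direction, we obtain
\begin{equation}\label{stage}
\P\big(0\con\{|y_i|\geq K\}\text{ in }W,\ 0\ncon T\text{ in }W'\big)\le2e^{-\tau N/4}.
\end{equation}

For $i=1,2$ we use (\ref{stage}) with $W=B_K$, $W'=B_{3K}$ and $T=\{|y_3|\geq K\}$. To check the hypothesis, take the slab centred at $x$ whose infinite directions are $e_{3-i}$ and $e_3$. In this slab, $x$ reaches any prescribed side of the square of radius $2K$ with probability at least $\tau$, by symmetry.

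For $i\geq3$ we use (\ref{stage}) with $W=B_{3K}$, $W'=\Sl_{4K}\cap B_R$ and $T=\partial B_R$, where $R>4K$.

Now suppose that $0\con\partial B_K$ and that none of these $D$ exceptional events occurs. The first two show that $0\con\{|y_i|\geq K\}$ in $B_{3K}$ for some $i\geq3$. The others then give $0\con\partial B_R$ in $\Sl_{4K}$. Letting $R\to\infty$ proves the lemma. \qed

\section{Final Remarks}

{\bf A)} Let $D\geq3$. Lemma \ref{crit} and the continuity of $\pi(N)$ in $p$ show that $\pi(N)\le N^{-\eta}$ whenever $p\le p_c(\Sl_N)$ and $N\geq N_0$ is a power of two. By monotonicity and the mean field bound, for all $N\geq1$,
\[\P_{p_c(\Z^D)}(0\con\partial B_N)\le CN^{-\eta},\qquad p_c(\Sl_N)-p_c(\Z^D)\le CN^{-\eta}.\]
In particular, the critical one-arm probability on $\Z^3$ decays at least polynomially, and the Grimmett--Marstrand theorem holds with a polynomial rate.

\medskip\noindent
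{\bf B)} The graph $G^{\vec k}$ enters only through (\ref{sand}). So Theorem \ref{main} also covers the models of Remark B of \cite{LSS}, in which each direction has its own sequence of lengths.

\medskip\noindent
{\bf C)} The exponent $c$ given by the proof is very small, and we prove no polynomial lower bound for $p_c(G^{\vec k})-p_c(\Z^{d(n+1)})$. We also do not settle Conjecture 1 of \cite{LSS}, which asserts that $\theta^{G^{\vec k}}\le\theta^{G^{\vec k'}}$ for $\vec k'=(k_1+1,\dots,k_n+1)$. Theorem \ref{main} gives this inequality up to an error $Ck^{-c}$, uniformly in $p$.

\end{document}
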